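# The Bender–Wu singularities of the cubic, quartic and Mathieu operators are square-root branch points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every complex coupling, the eigenvalues of the cubic oscillator, the even quartic oscillator and the Mathieu operator have algebraic multiplicity at most two. Every level crossing is a nondegenerate square-root branch point, and we classify all crossings by two quantum numbers. For the PT-symmetric cubic oscillator we deduce that each pair of levels leaves the real axis exactly once, in the natural order. The proof uses an exact version of Riemann's period inequality, which turns the crossing condition into a fixed-point equation for a contraction of the hyperbolic plane.

## 1. Introduction

For $a\in\mathbb C$ consider the operators

- **(C)** $-\partial_x^2+i(x^3+ax)$ on $L^2(\mathbb R)$;
- **(Q)** $-\partial_x^2+x^4+ax^2$ on $L^2(\mathbb R)$;
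- **(M)** $-\partial_x^2+2q\cos 2x$ on $L^2(\mathbb R/2\pi\mathbb Z)$, where $q=-e^{2a}$ is any nonzero complex number.

In each case the eigenvalues are the zeros of an entire function $F(a,E)$, and the algebraic multiplicity is the order of the zero in $E$. A *crossing* is a point where $F=\partial_EF=0$. The singularities of the eigenvalues as functions of $a$ occur at crossings.

### Previous results

**The quartic oscillator.** In 1969 Bender and Wu [BW] predicted, by WKB arguments, that the levels are joined at a doubly infinite array of square-root branch points. This picture was supported by Shanley's computations [Sha] and the semiclassical analysis of Delabaere and Pham [DP]. Loeffel and Martin [LM] excluded singularities from $|\arg a|<2\pi/3$. Eremenko and Gabrielov [EG1] proved that all singularities are algebraic and that all levels of the same parity are branches of one function. Their theorem does not bound the order of branching.

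**The cubic oscillator.** Shin [Sh1] proved that the spectrum is real for $a\ge0$. The theorem of Grecchi and Martinez [GM] on $-\partial_x^2+x^2+i\sqrt b\,x^3$ says, with $a=\frac13b^{-4/5}$, that there is no crossing in $|\arg a|\le4\pi/5$. Crossings outside this sector were studied numerically and semiclassically in [Al, DT].

Delabaere and Trinh [DT] observed that $E_{2n}$ and $E_{2n+1}$ meet at a negative value of $a$ and become complex. Eremenko and Gabrielov [EG2] proved that these two levels lie on one real analytic curve. Giachetti and Grecchi [GiG] showed that they meet, and explicitly left open whether they meet only once. Recently Ramond [R] proved reality and simplicity for $a>-2.4364$. Numerically, the first meeting is at $a\approx-2.6118$.

**The Mathieu operator.** Double points have been computed since Mulholland and Goldstein [MG]; see [BC]. The singularities are known to be algebraic and to have no finite limit point ([MS, §2.22], [DLMF, §28.7]).

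I know of no earlier proof, for any of the three families, that excludes triple eigenvalues or enumerates all crossings.

### New results

**Theorem 1.** *In cases (C), (Q) and (M), every crossing $(a_*,E_*)$ satisfies $\partial_aF\ne0$ and $\partial_E^2F\ne0$. Thus no eigenvalue has algebraic multiplicity greater than two, and near a crossing the two eigenvalues are*
$$E_\pm(a)=E_*\pm c\,(a-a_*)^{1/2}+O(|a-a_*|),\qquad c\neq0 .$$

Section 3 attaches two numbers $\theta,\theta'$ to each crossing. They are canonical branches of the arguments of two cross-ratios of Stokes data, and are exact counterparts of the classical actions. Put $(\mu,\mu')=(1,1),(2,1),(2,2)$ in cases (C), (Q), (M) respectively. For integers $p,r\ge0$ define the disjoint triangles
$$D_{p,r}=\big\{\big((2p+1)\pi+\mu\varphi,\ (2r+1)\pi+\mu'\psi\big):\ \varphi,\psi>0,\ \varphi+\psi<\pi\big\}.$$

**Theorem 2.** *At every crossing, $(\theta,\theta')$ lies in some $D_{p,r}$. Each $D_{p,r}$ corresponds to exactly one crossing in case (C), exactly one pair $(a,E),(\bar a,\bar E)$ in case (Q), and exactly one pair $(\pm q,E)$ in case (M).*

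**Theorem 3.** *In case (C) there are numbers $0>a_0>a_1>\cdots$, tending to $-\infty$, with the following properties. The levels $E_{2n}<E_{2n+1}$ continue from $[0,\infty)$ to $(a_n,\infty)$ as real simple eigenvalues, and merge at $a_n$. For real $a$ there are no other real eigenvalues, and there are exactly $2\,\#\{n:a_n>a\}$ non-real eigenvalues, counted with multiplicity.*

We do not determine which perturbative levels meet at a given non-real crossing.

The main external input is the grafting theorem of Gupta–Mj and Ghosh–Gupta, stated in Section 3. Parametrizing spectral curves by asymptotic values is the method of Eremenko and Gabrielov [EG1], and our cross-ratios are Fock–Goncharov coordinates [FG]. The key new estimate is Theorem 5. Its proof borrows an idea from Scannell and Wolf's work on compact surfaces [SW]: linearize the curvature equation of the grafted metric and integrate by parts.

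Throughout, $\mathbb H=\{\operatorname{Im}z>0\}$, $\overline{\mathbb H}=\mathbb H\cup\mathbb R$, and a dot denotes $\partial/\partial E$ at fixed $a$ and $x$.

## 2. Wronskians

Use $ix$ as the independent variable in cases (C) and (M). The three eigenvalue equations become $y''=Py$ with
$$P=x^3-ax+E,\qquad P=x^4+ax^2-E,\qquad P=2e^{2a}\cosh2x+E .$$

In case (C) put $n=5$ and $\xi=\frac25x^{5/2}-ax^{1/2}$. In case (Q) put $n=6$ and $\xi=\frac13x^3+\frac a2x$. By Sibuya [Si, Theorem 6.1] there are unique solutions $y_j$, $j\in\mathbb Z$, with
$$y_j=(2i)^{-1/2}\,i^j\,x^{-(n-2)/4}\,e^{-(-1)^j\xi}\big(1+O(|\xi|^{-1/6})\big)\tag{1}$$
as $x\to\infty$ in closed subsectors of $|\arg x-2\pi j/n|<3\pi/n$. They are entire in $(x,a,E)$, and (1) is locally uniform in $(a,E)$. The solution $y_j$ decays in the $j$th Stokes sector, $|\arg x-2\pi j/n|<\pi/n$. Uniqueness gives $y_{j+n}=-y_j$, and in case (Q) also $y_{j+3}(x)=iy_j(-x)$.

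In case (M) put $\xi=e^{x+a}$. There are solutions $R_j$ with the same properties, with $x^{-(n-2)/4}$ replaced by $e^{-(x+a)/2}$. Here (1) holds as $\operatorname{Re}x\to+\infty$ in closed substrips of $|\operatorname{Im}(x+a)-\pi j|<3\pi/2$; see [O, Chapter 7]. Put $L_j(x)=iR_j(-x)$. The substitution $x\mapsto x-i\pi$ takes $R_j$ to $R_{j+1}$ and $L_j$ to $L_{j-1}$.

Regard the Stokes sectors as the vertices of a polygon, listed counterclockwise. In cases (C) and (Q) the list is $0,\dots,n-1$. In case (M), naming each sector after its decaying solution, it is $\dots,R_0,R_1,\dots$ followed by $\dots,L_0,L_1,\dots$.

Write $y_\alpha$ for the solution at the vertex $\alpha$, and $\alpha^+$ for the next vertex. If $\alpha$ precedes $\beta$ in the list, put
$$[\alpha\beta]=[\beta\alpha]=y_\alpha y_\beta'-y_\alpha'y_\beta .$$
By (1), $[\alpha\alpha^+]=1$. Four vertices in cyclic order satisfy the Plücker relation
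$$[\alpha\gamma][\beta\delta]=[\alpha\beta][\gamma\delta]+[\beta\gamma][\delta\alpha].$$

Define sets of diagonals $e_k$ and exponents $m_k$ as follows.

| Case | Index | Diagonals | $m_k$ |
|---|---|---|---|
| (C) | $k\in\mathbb Z/5$ | $e_0,\dots,e_4=\{41\},\{24\},\{02\},\{30\},\{13\}$ | $1$ |
| (Q) | $k\in\mathbb Z/6$ | $e_0,\dots,e_5=\{03\},\{13,40\},\{14\},\{24,51\},\{25\},\{35,02\}$ | $1$ for even $k$, $2$ for odd $k$ |
| (M) | $k\in\mathbb Z$ | $e_k=\{R_jL_{k-j}:j\in\mathbb Z\}$ | $2$ |

By the symmetries above, all diagonals in $e_k$ have the same Wronskian, which we call $X_k(a,E)$. The Plücker relation gives
$$X_{k-1}X_{k+1}=1+X_k^{m_k}.\tag{2}$$

Each $\mathcal T_k=e_k\cup e_{k+1}$ is a triangulation. A diagonal $\alpha\gamma$ of $\mathcal T_k$ lies in a quadrilateral $\alpha\beta\gamma\delta$ formed by two triangles. Inspection shows that its cross-ratio is
$$Y_{\alpha\gamma}:=\frac{[\beta\gamma][\delta\alpha]}{[\alpha\beta][\gamma\delta]}=\begin{cases}X_{k+1}^{m_{k+1}},&\alpha\gamma\in e_k,\\ X_k^{-m_k},&\alpha\gamma\in e_{k+1}.\end{cases}\tag{3}$$

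In cases (C) and (Q) the spectral determinant is $F=X_0$. In case (M) it is $F=\mathcal D^2-4$, where $\mathcal D$ is the trace of translation by $i\pi$ on the space of solutions. That translation has determinant one, so $R_{-1}+R_1=\mathcal DR_0$ and $X_{k-1}+X_{k+1}=\mathcal DX_k$. Using (2), we obtain
$$\begin{aligned}
\text{(C)}\quad&F=\frac{1+X_2+X_3}{X_2X_3},\\
\text{(Q)}\quad&F=\frac{(1+X_2)^2+X_3^2}{X_2X_3^2}=\frac{(1+X_4)^2+X_3^2}{X_4X_3^2},\\
\text{(M)}\quad&F=\frac{\big(1+(X_k+X_{k+1})^2\big)\big(1+(X_k-X_{k+1})^2\big)}{X_k^2X_{k+1}^2}\quad\text{for every }k.
\end{aligned}\tag{4}$$

## 3. Chambers in parameter space

Take a triangulation $\mathcal T$ and a number $z_e\in\overline{\mathbb H}$ for each diagonal $e$. We build a surface $\Sigma$ from three kinds of pieces.

**Triangles.** Take an ideal hyperbolic triangle for each triangle of $\mathcal T$. Let its vertices be $\alpha,\beta,\gamma$ in counterclockwise order. Associate with the side $\alpha\gamma$ the isometry $g$ onto the ideal triangle in $\mathbb H$ that sends $\alpha,\beta,\gamma$ to $\infty,-1,0$. Put
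$$\zeta=s+it=\log(i/g).$$
The side is the line $t=0$, and the triangle lies in $-\pi/2<t\le0$. Along the side, $s\to+\infty$ at $\gamma$ and $s\to-\infty$ at $\alpha$.

**Half-planes.** If the side is a side of the polygon, so that $\alpha=\gamma^+$, attach the half-plane $t\ge0$.

**Strips.** If the side is a diagonal $e$, attach the strip $0\le t\le\operatorname{Im}z_e$. Glue the neighbouring triangle, with coordinate $\tilde\zeta$, to its upper edge by the rule
$$\zeta+\tilde\zeta=z_e.\tag{5}$$

The functions $e^\zeta$ on adjacent pieces differ by Möbius maps. Hence any one of them continues to a locally univalent meromorphic function on $\Sigma$, the *developing map*. The ends of the pieces at a vertex fit together into a logarithmic tract of this map, that is, a universal cover of a punctured disc.

This construction is called *grafting*. The numbers $\operatorname{Re}z_e$ are the shear coordinates of an ideal polygon. The diagonals, with *weights* $\operatorname{Im}z_e$, form a measured lamination on it.

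We say that $y''=Py$ has *type* $(\mathcal T,(z_e))$ if the $x$-plane can be identified conformally with $\Sigma$ so that the developing map is a ratio of two solutions and the tract at each vertex is the tract of the corresponding Stokes sector.

In that situation $g$ is the ratio of solutions with asymptotic values $\infty,-1,0$ in the sectors $\alpha,\beta,\gamma$. These values are distinct, so every edge of $\mathcal T$ has nonzero Wronskian. Rule (5) reads $e^{z_e}=-1/(g\tilde g)$. Evaluating at the fourth vertex $\delta$, where $\tilde g=-1$ and $g=1/Y_e$, gives
$$e^{z_e}=Y_e .$$

We use the following extension of a theorem of Thurston. It is [GuM, Theorem 1.2] for the disc and [GhG, Theorem 1.1] in general.

**Grafting theorem.** *Let $S$ be a compact oriented surface with marked points on its boundary, at least one on each boundary circle and at least three in all. Consider pairs consisting of a hyperbolic structure on $S$, with geodesic boundary arcs and ideal vertices at the marked points, and a measured geodesic lamination in its interior. Graft along the lamination, and with infinite weight along the boundary arcs. This gives a homeomorphism onto the space of marked meromorphic projective structures. A boundary circle with $n$ marked points corresponds to a pole of order $n+2$, and its ideal vertices correspond to the $n$ Stokes sectors.*

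Grafting commutes with relabelling the vertices and with reversing orientation. Since it is bijective, symmetric equations correspond exactly to symmetric data.

**Proposition 4.** *For each $k$ there is a continuous injection $\Phi_k:\overline{\mathbb H}^2\to\mathbb C^2$ such that the equation with $(a,E)=\Phi_k(z,w)$ has type $\mathcal T_k$, with parameter $z$ on $e_k$ and $w$ on $e_{k+1}$. Call its image the chamber $C_k$. Then:*

1. *On $C_k$ we have $X_{k+1}^{m_{k+1}}=e^z$ and $X_k^{-m_k}=e^w$.*
2. *$\Phi_k$ maps $\mathbb H^2$ biholomorphically onto an open set.*
3. *Every zero of $F$ lies in some chamber.*
4. *The diagonals of positive weight, and their weights, are determined by $(a,E)$.*
5. *If $\operatorname{Im}z=0$, then $\Phi_k(z,w)=\Phi_{k+1}(z',-z)$ for some $z'$ with $\operatorname{Im}z'=\operatorname{Im}w$.*

*Proof.* For a disc with $n$ marked points, the projective structures are the equations with $P$ a polynomial of degree $n-2$ and labelled sectors, up to affine changes of $x$. Each has a unique monic centred representative with the labelling of Section 2. A lamination is a system of disjoint weighted diagonals.

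For $n=5$ this is the family (C). For $n=6$, the structures invariant under $j\mapsto j+3$ form the family (Q). In either case every admissible system of diagonals is contained in some $\mathcal T_k$.

For (M), take an annulus with two marked points on each boundary circle. The projective structures are the equations
$$P=\sum_{|l|\le2}c_le^{lx},\qquad c_2c_{-2}\neq0,$$
on $\mathbb C/2\pi i\mathbb Z$, up to translation, with the sectors in $\mathbb C$ labelled $R_j,L_j$. Invariance under $R_j\mapsto R_{j+1}$, $L_j\mapsto L_{j-1}$ means that $P$ has period $i\pi$. The positions of $R_0$ and $L_0$ determine logarithms of $c_2$ and $c_{-2}$, and a unique translation makes both equal to the same number $2a$. So the invariant structures form exactly the family (M), with $(a,E)\in\mathbb C^2$.

A measured lamination on this annulus consists of arcs between marked points and possibly the core geodesic. An arc $R_jR_{j+2}$ or $L_jL_{j+2}$ crosses its translate. An invariant lamination is therefore either carried by some $\mathcal T_k$ or a multiple of the core geodesic. Grafting along a closed geodesic does not change its holonomy, which is hyperbolic. So $\mathcal D^2\ne4$ in the latter case.

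In all three cases, shear coordinates and weights now define $\Phi_k$. Statements 3 and 4 follow from the grafting theorem, and statement 1 is formula (3). The set $\Phi_k(\mathbb H^2)$ is open by invariance of domain. The inverse of $\Phi_k$ is continuous on it, hence holomorphic by statement 1, and this proves statement 2.

Finally, if $\operatorname{Im}z=0$, the lamination is carried by $e_{k+1}\subset\mathcal T_{k+1}$. The parameter on $e_{k+2}$ is then real, and equals $-z$ by statement 1. ∎

On $C_k$ we put $(\theta,\theta')=(\operatorname{Im}z,\operatorname{Im}w)$. In case (Q) with $k$ odd we reverse the order, so that $\theta$ is always the weight of the long diagonal.

## 4. An exact period inequality

Put $\lambda_k=\dot X_k/X_k$.

**Theorem 5.** *At every point of $C_k$,*
$$\operatorname{Im}\big(\lambda_{k+1}\overline{\lambda_k}\big)>0 .$$
*In particular, $\lambda_k$ and $\lambda_{k+1}$ are nonzero and $\tau_k:=\lambda_{k+1}/\lambda_k\in\mathbb H$.*

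In the semiclassical limit the $\lambda_k$ become periods of $dx/\sqrt P$, and the theorem becomes Riemann's inequality. The theorem itself involves no limit.

*Proof.* Fix a point $(a,E_0)\in C_k$ and the corresponding decomposition of the $x$-plane into pieces. The pieces stay fixed throughout.

**Step 1: variations.** For $E$ near $E_0$, continue to define each $g$ as the ratio of solutions with asymptotic values $\infty,-1,0$ at $\alpha,\beta,\gamma$. Then
$$e^{\zeta}=C(E)\,y_\alpha/y_\gamma,$$
with $C$ holomorphic and nonzero. At $E=E_0$, regard $v=\dot\zeta$ as a holomorphic function of $\zeta$ on the triangle and the adjoining strip or half-plane. In this proof a prime on $v$ means $d/d\zeta$. Put
$$u=\operatorname{Re}v',\qquad V=\operatorname{Im}v .$$
These functions are harmonic, and $V_t=u$.

For a diagonal $e$, the identity $\zeta+\tilde\zeta=\log Y_e$ holds for all $E$ near $E_0$. With $\dot z_e=\dot Y_e/Y_e$ it gives $v+\tilde v=\dot z_e$. Therefore
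$$u=\tilde u,\qquad u_t=-\tilde u_{\tilde t},\qquad V=\operatorname{Im}\dot z_e-\tilde V.\tag{6}$$

The three functions $g$ of one triangle differ by automorphisms of $\mathbb H$ that do not depend on $E$. So they define the same density
$$\rho=\frac{|g_x|}{\operatorname{Im}g}=\frac{|\zeta_x|}{\cos(\operatorname{Im}\zeta)},$$
which satisfies $\Delta\log\rho=\rho^2$ in the $x$-plane. Let $U$ be the derivative of $\log\rho$ as $E$ moves from $E_0$ in the real direction. Then, in the coordinate of any of the three sides,
$$U=u+V\tan t,\qquad\text{and}\qquad \Delta U=2\rho^2U\ \text{ in the }x\text{-plane}.\tag{7}$$
On the side $t=0$ this gives $U=u$ and $U_t=u_t+V$.

**Step 2: behaviour at infinity.** At a vertex $\gamma$ put $\eta=\log(y_{\gamma^+}/y_\gamma)$. Let $e^{-\xi_\gamma}$ be the exponential factor of $y_\gamma$ in (1). Both solutions satisfy (1) in closed subsectors of $-\pi/2<\arg\xi_\gamma<3\pi/2$. There
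$$\eta=2\xi_\gamma+\text{const}+O(|\xi_\gamma|^{-1/6}),$$
and the first two terms do not depend on $E$. Thus $\eta$ is a conformal coordinate on a region
$$\Omega=\{|\eta|>R,\ -\pi/3<\arg\eta<4\pi/3\}.$$
Cauchy's inequalities, first in $E$ and then in $\eta$, give
$$\partial_\eta^j\dot\eta=O(|\eta|^{-j-1/6}),\qquad -\pi/4\le\arg\eta\le5\pi/4.\tag{8}$$

The tract at $\gamma$ is a right half-plane in the coordinate $\eta$. For an edge $e=\alpha\gamma$, the solution $y_\alpha$ equals $\pm[\alpha\gamma]\,y_{\gamma^+}$ plus a multiple of $y_\gamma$. So in this tract
$$\zeta=\eta+\log\big(\pm C\,[\alpha\gamma]\big)+\log\big(1+b(E)e^{-\eta}\big),\tag{9}$$
with $b$ holomorphic. Hence the ends at $\gamma$ of the triangles and strips lie in $\Omega$ and have $\operatorname{Im}\eta$ bounded.

If $\alpha=\gamma^+$, then $b=0$. By analytic continuation, the whole attached half-plane then lies in $\Omega$, apart from a compact set.

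Differentiate (9) in $E$ and use (8). For a diagonal, argue in the same way at its other end $\alpha$. In all these ends and half-planes we obtain
$$v=O(1),\qquad v',\,v''=O(|\zeta|^{-7/6}).\tag{10}$$
Put $\lambda_e=\partial_E\log[\alpha\gamma]$. In the strip of $e$, the function $v$ tends to $\dot C/C+\lambda_e$ at $\gamma$ and to $\dot C/C-\lambda_e$ at $\alpha$. So on each horizontal line of that strip,
$$\int_{-\infty}^\infty u\,ds=2\operatorname{Re}\lambda_e.\tag{11}$$

**Step 3: Green's formula.** For each side of each triangle put
$$I=\int_{t=0}u\,(u_t+V)\,ds .$$
This converges absolutely by (10).

We apply Green's formula to truncations of each piece. By (10), the terms on the cross-cuts of triangles and strips tend to zero. On a semicircle of radius $R$ in a half-plane they are $O(R^{-1/6})$.

For a triangle, the outward normal on each side is $\partial_t$, and (7) gives
$$\sum_{\text{three sides}}I=\iint\big(|\nabla U|^2+2\rho^2U^2\big)\ge0.\tag{12}$$

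For a half-plane, the identity $uu_t+VV_t=u(u_t+V)$ gives
$$-I=\iint\big(|\nabla u|^2+|\nabla V|^2\big)>0.\tag{13}$$
To see that this is strict, suppose that $v=\dot\zeta$ is constant. Then $\dot\zeta_x=0$. Since $e^\zeta$ is a ratio of solutions, $P=\frac14\zeta_x^2-\frac12\{\zeta,x\}$, where the braces denote the Schwarzian derivative. This would give $\dot P=0$, whereas $\dot P=\pm1$.

For the strip of a diagonal $e$, (6) and (11) give
$$-I-\tilde I+2\operatorname{Im}\dot z_e\operatorname{Re}\lambda_e=\iint\big(|\nabla u|^2+|\nabla V|^2\big)\ge0.\tag{14}$$
This also holds when the strip has width zero.

Add (12), (13) and (14) over all pieces. In case (M) the construction is invariant under translation by $i\pi$, and we add over the finitely many pieces modulo this translation. Every $I$ cancels, leaving
$$\sum_e\operatorname{Im}\dot z_e\,\operatorname{Re}\lambda_e>0 .$$
By (3), $\dot z_e=m_{k+1}\lambda_{k+1}$ on $e_k$ and $\dot z_e=-m_k\lambda_k$ on $e_{k+1}$. Counting diagonals, the sum equals $\operatorname{Im}(\lambda_{k+1}\overline{\lambda_k})$ in case (C), and twice that in cases (Q) and (M). ∎

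## 5. Proofs of Theorems 1 and 2

### 5.1. The crossing equation

In cases (C) and (Q), the determinant $F=X_0$ does not vanish on $C_{-1}\cup C_0$. On $C_1$ we have $F=(1+X_1^{m_1})/X_2$, and $\lambda_1\ne0$ by Theorem 5. So all eigenvalues there are simple. The same argument applies to $C_{-2}$.

Call the remaining chambers *active*. They are $C_2$ in case (C), $C_2$ and $C_3$ in case (Q), and every $C_k$ in case (M). Every crossing lies in an active chamber.

For an active chamber $C_k$, formula (4) expresses $F$ as a Laurent monomial in $X_k,X_{k+1}$ times
$$\prod_{\varepsilon,\varepsilon'}\big(1-\varepsilon X_k-\varepsilon'X_{k+1}\big),\qquad \varepsilon^{m_k}=(\varepsilon')^{m_{k+1}}=-1 .$$
Two different factors have no common zero with $X_kX_{k+1}\ne0$. So exactly one factor vanishes at a zero of $F$ in $C_k$.

For that factor put $B=\varepsilon'X_{k+1}$, so that $\varepsilon X_k=1-B$ on the spectral curve. Along this curve, up to a nonvanishing holomorphic factor,
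$$\partial_EF\ \text{ equals }\ (1-B)+B\tau_k.\tag{15}$$
The crossing condition is therefore
$$B=\frac1{1-\tau_k}.\tag{16}$$

By Theorem 5, a crossing has $B\in\mathbb H$. By Proposition 4, its chamber coordinates are
$$z=m_{k+1}\log B+(2p+1)\pi i,\qquad w=-m_k\log(1-B)+(2r+1)\pi i\tag{17}$$
for some integers $p,r$, with principal logarithms.

The numbers $\varphi=\arg B$ and $\psi=-\arg(1-B)$ are two angles of the Euclidean triangle with vertices $0,1,B$. So they are positive and $\varphi+\psi<\pi$. Since $\operatorname{Im}z,\operatorname{Im}w\ge0$, there are three possibilities:

- (i) $p,r\ge0$;
- (ii) $p=-1$, $r\ge0$, $m_{k+1}=2$ and $\operatorname{Re}B\le0$;
- (iii) $r=-1$, $p\ge0$, $m_k=2$ and $\operatorname{Re}B\ge1$.

### 5.2. Cases (ii) and (iii) do not occur

Let $m_{k+1}=2$, $m=m_k=m_{k+2}$ and $r\ge0$. For $B\in\mathbb H$ define
$$\Psi(B)=\begin{cases}\Phi_k\big(2\log B-\pi i,\ -m\log(1-B)+(2r+1)\pi i\big),&\operatorname{Re}B\le0,\\[2pt] \Phi_{k+1}\big(m\log(1+B)+(2r+1)\pi i,\ \pi i-2\log B\big),&\operatorname{Re}B\ge0.\end{cases}$$
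The first line is case (ii). The second is case (iii) for $C_{k+1}$, with $1+B$ in place of $B$ and $r$ in place of $p$. It suffices to show that no $\Psi(B)$ is a crossing.

In both lines $X_{k+1}^2=-B^2$, so (2) gives $X_kX_{k+2}=1-B^2\neq0$.

On the imaginary axis the first line has
$$\operatorname{Im}z=0,\qquad \operatorname{Im}w=m\arg(1+B)+(2r+1)\pi,\qquad |X_{k+2}|=|1+B| .$$
By statements 1 and 5 of Proposition 4, it agrees there with the second line. Thus $\Psi$ is continuous, and holomorphic off the imaginary axis. By Morera's theorem it is holomorphic on $\mathbb H$.

Theorem 5 gives $\lambda_{k+1}\ne0$ along $\Psi$. Differentiating (2) in $E$ gives
$$\lambda_k+\lambda_{k+2}=-\frac{2B^2}{1-B^2}\,\lambda_{k+1}.$$
Hence the two expressions
$$h(B)=-\frac{\lambda_k}{\lambda_{k+1}}-\frac B{1-B}=\frac{\lambda_{k+2}}{\lambda_{k+1}}-\frac B{1+B}$$
define the same holomorphic function on $\mathbb H$. By (16), a crossing in either half is a zero of $h$.

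Apply Theorem 5 to the first expression when $\operatorname{Re}B\le0$, and to the second when $\operatorname{Re}B\ge0$. Since $\operatorname{Im}\frac B{1\pm B}=\operatorname{Im}B/|1\pm B|^2$, we get
$$\operatorname{Im}h(B)>-\frac{\operatorname{Im}B}{1+|B|^2}\qquad(B\in\mathbb H).$$
The right side tends to zero at every boundary point, including $\infty$. The minimum principle gives $\operatorname{Im}h\ge0$.

As $B\to1$, the point $\Psi(B)$ converges to a point of $C_{k+1}$, so $\operatorname{Im}h$ has a positive limit by Theorem 5. The strong minimum principle now gives $\operatorname{Im}h>0$ everywhere. So $h$ has no zero.

### 5.3. Case (i) gives exactly one crossing

Fix an active chamber $C_k$ and integers $p,r\ge0$. Formula (17) defines holomorphic maps $z,w:\mathbb H\to\mathbb H$. By Proposition 4,
$$\Psi_{p,r}(B)=\Phi_k\big(z(B),w(B)\big)$$
is an injective holomorphic immersion into $\{F=0\}$. By (16), the crossings in its image correspond to the fixed points of
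$$T:\mathbb H\to\mathbb H,\qquad T(B)=\frac1{1-\tau_k(\Psi_{p,r}(B))}.$$

Let $d$ be the hyperbolic distance on $\mathbb H$. Since $\operatorname{Im}z\ge\pi$ and $|dz/dB|\le2/|B|$,
$$\frac{|dz|}{\operatorname{Im}z}\le\frac2\pi\,\frac{|dB|}{\operatorname{Im}B},$$
and the same holds for $w$.

By Theorem 5, the function $1/(1-\tau_k\circ\Phi_k)$ maps all of $\mathbb H^2$ holomorphically into $\mathbb H$. The Schwarz lemma for the bidisc therefore gives
$$d\big(T(B_1),T(B_2)\big)\le\max\big\{d(z(B_1),z(B_2)),\ d(w(B_1),w(B_2))\big\}\le\frac2\pi\,d(B_1,B_2).$$
By the contraction principle, $T$ has exactly one fixed point $B_*$, and $|T'(B_*)|\le2/\pi$. So $T(B)-B$ has a simple zero at $B_*$. By (15), so does $(\partial_EF)\circ\Psi_{p,r}$.

At this crossing $X_k,X_{k+1}$ are local coordinates, and $F$ is a nonvanishing function times one linear factor. Hence $dF\ne0$, and therefore $\partial_aF\ne0$. The nonzero tangent vector $\Psi_{p,r}'(B_*)$ lies in the kernel of $dF$, so it is a multiple of $\partial_E$. The simplicity of the zero now gives $\partial_E^2F\ne0$.

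The expansion of $E_\pm(a)$ follows from the implicit function theorem. This proves Theorem 1.

We have also shown that every crossing lies in $\Phi_k(\mathbb H^2)$ for an active $k$, and that each active chamber contains exactly one crossing for each triangle $D_{p,r}$. These open sets are disjoint by statement 4 of Proposition 4.

In case (C) there is one active chamber. In case (Q), complex conjugation reflects the vertices by $j\mapsto-j$. It exchanges $C_2$ and $C_3$ and preserves $(\theta,\theta')$.

In case (M), replacing $a$ by $a+i\pi/2$ replaces $q$ by $-q$. This amounts to translating $x$ by $i\pi/2$ and shifting the labels $L_j$ by one, so it takes $\Phi_k(z,w)$ to $\Phi_{k+1}(z,w)$. Modulo $a\mapsto a+i\pi$ there are thus two chambers, exchanged by $q\mapsto-q$. This proves Theorem 2. ∎

## 6. Proof of Theorem 3

We use two known facts about (C).

- **(F1)** On each component of the real spectral locus $\{F=0\}\cap\mathbb R^2$, the coordinate $a$ tends to $+\infty$ at both ends. Over $a\ge0$ each component consists of the graphs of two distinct levels [EG2, Theorem 4.1].
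- **(F2)** For $a$ in a bounded real interval, all eigenvalues outside a fixed disc are real and simple. This follows from the eigenvalue asymptotics, which are locally uniform in $a$ ([Si, Theorem 29.1], [Sh2]).

**Coordinates on the real locus.** Complex conjugation exchanges $e_k$ with $e_{-k}$, and $|X_k|$ with $|X_{-k}|$. At a real point the lamination is invariant under this reflection. Since $e_1$ crosses $e_4$, the lamination is either carried by $e_0$ or has equal positive weights on $e_2$ and $e_3$. In the first case the point lies in $C_0$, where $F\ne0$. So the real spectral locus lies in $\Phi_2(\mathbb H^2)$.

On this set conjugation acts by $(z,w)\mapsto(-\bar w,-\bar z)$. Its real points are therefore $\Phi_2(z,-\bar z)$ with $z=\sigma+i\theta\in\mathbb H$. The map $(\sigma,\theta)\mapsto(a,E)$ is a diffeomorphism onto an open subset of $\mathbb R^2$.

At these points $X_3=\overline{X_2}=e^z$. By (4), the real spectral locus is $1+2e^\sigma\cos\theta=0$. Its components are
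$$\Gamma_n:\qquad\sigma=-\log(-2\cos\theta),\qquad|\theta-(2n+1)\pi|<\pi/2,\qquad n\ge0 .$$

**One meeting on each component.** Conjugation exchanges the crossings labelled $(p,r)$ and $(r,p)$. By Theorem 2, the real crossings are exactly those labelled $(n,n)$, and that crossing lies on $\Gamma_n$. Thus $a$ has exactly one critical point on $\Gamma_n$.

By (F1), this point is a minimum, with value $a_n<0$. So $\Gamma_n$ consists of two graphs over $[a_n,\infty)$ that meet only at $a_n$.

**Order of the meetings.** We have $\lambda_3=\overline{\lambda_2}=\dot\sigma+i\dot\theta$, so Theorem 5 says $\dot\sigma\dot\theta>0$. Also
$$a_\sigma\dot\sigma+a_\theta\dot\theta=0,\qquad(a_\sigma,a_\theta)\ne(0,0).$$
Hence $a_\sigma$ and $a_\theta$ never vanish and have opposite signs throughout $\mathbb H$.

On $\Gamma_n$ we have $\sigma\ge-\log2$, and $\theta$ stays in a compact subset of $(0,\infty)$. If $a_\sigma$ were negative, $a$ would be bounded above on $\Gamma_n$, contrary to (F1). So
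$$a_\sigma>0>a_\theta.\tag{18}$$
Since $\Gamma_{n+1}$ is the translate of $\Gamma_n$ by $2\pi$ in $\theta$, it follows that $a_{n+1}<a_n$.

**Identification of the levels.** By (18), the set $\{a=0\}$ in the $(\sigma,\theta)$ half-plane is a graph over a set of values of $\theta$. That set is an interval. Indeed, if $a(\sigma_1,\theta_1)=a(\sigma_2,\theta_2)=0$ and $\theta_1<\theta<\theta_2$, then $a(\sigma_1,\theta)<0<a(\sigma_2,\theta)$.

Along this connected graph $E$ is injective, hence monotone in $\theta$. It is increasing, because the eigenvalues at $a=0$ tend to $+\infty$. Each $\Gamma_n$ meets the graph twice, so $\Gamma_n$ contains $E_{2n}(0)$ and $E_{2n+1}(0)$.

**Counting non-real eigenvalues.** Crossings form a closed discrete set by Theorem 1. With (F2), this gives $a_n\to-\infty$.

By (F2), the non-real eigenvalues stay bounded while $a$ ranges over a bounded real interval. A simple real eigenvalue remains real under small real changes of $a$, because the spectrum is symmetric under conjugation. By Hurwitz's theorem, the number of non-real eigenvalues is therefore locally constant away from the $a_n$. It is zero for $a\ge0$ by [Sh1]. By Theorem 1, it increases by two as $a$ decreases through each $a_n$. ∎
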